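\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts,hyperref}

\title[A nonlinear Hoffman bound and the odd distance graphs]{A nonlinear Hoffman bound for operators and the measurable chromatic number of odd distance graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{47B25, 05C50, 52C10, 42B10}
\keywords{independence ratio, measurable chromatic number, Hoffman bound, odd distance graph, Favard length, decoupling}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\chim}{\chi_{\rm m}}
\newcommand{\oalpha}{\overline{\alpha}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Scal}{\mathcal{S}}

\newtheorem{defin}{Definition}[section]
\newtheorem{definition}[defin]{Definition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fav}{Fav}
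\DeclareMathOperator{\Real}{Re}

\begin{document}

\begin{abstract}
We strengthen the Hoffman bound of Bachoc, DeCorte, Oliveira, and Vallentin for adjacency operators. In the new bound the bottom of the spectrum may be discarded, at a price measured in an $L^p$-norm. We apply this to the graph on the Euclidean plane defined by the distances $1, 3, \ldots, 2N-1$ and show that its measurable chromatic number has order exactly~$N$ and its independence ratio has order exactly~$1/N$. For this graph the Hoffman bound gives at most order~$\sqrt{N}$, whichever signed measure is used. More generally, the area of a planar set without odd distances is at most a constant times its Favard length.
\end{abstract}

\maketitle

\section{Introduction}

The smallest eigenvalue of a regular graph controls both its chromatic number and its independence ratio, by results of Hoffman~\cite{Hoffman} and Lov\'asz~\cite{Lovasz}. Bachoc, DeCorte, Oliveira, and Vallentin~\cite[Theorems 2.2--2.4]{BDOV} carried these results over to bounded, self-adjoint operators. Let $A$ be the adjacency operator of a regular graph on a probability space, normalized to have degree one, and let $m(A)$ be the minimum of its spectrum. If there is an independent set of positive measure, their bounds read
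\begin{equation}
\label{eq:hoffman}
\oalpha(A) \leq \frac{-m(A)}{1 - m(A)} \qquad\text{and}\qquad \chi(A) \geq \frac{1 - m(A)}{-m(A)}.
\end{equation}
They worked out three examples: the unit distance graph, the single inner product graph on the sphere, and the odd distance graph.

Much more is now known about the first two examples. Bachoc, Passuello, and Thiery~\cite{BPT} and DeCorte and Pikhurko~\cite{DP} added combinatorial constraints to the spectral bound, and DeCorte, Oliveira, and Vallentin~\cite{DOV} gave an exact formulation by completely positive functions. Recently, Davies~\cite{Davies26} bounded the independence ratio of the unit distance graph on~$\R^n$ by $(2+o(1))^{-n}$, and Ibiapina, Gomes, Pio, Belo, and Ferreira~\cite{IGPBF} proved the double cap conjecture. The third example concerns the graph~$G_N$ on~$\R^2$ in which two points are adjacent when their distance is one of $1, 3, \ldots, 2N-1$. Its measurable chromatic number tends to infinity with~$N$. Steinhardt~\cite{Steinhardt} proved this by the spectral method, see also \cite[Section 3.3]{BDOV}. That no finite measurable coloring avoids all odd distances goes back to Furstenberg, Katznelson, and Weiss~\cite{FKW}, and Davies~\cite{DaviesOdd} removed the measurability assumption. We know of no lower bound for $\chim(G_N)$ in the literature which grows faster than~$\sqrt{N}$, and we will see that the bounds of~\cite[Section 3]{BDOV} cannot give one.

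In this paper we show that the most negative part of the spectrum can be ignored when it is small in a suitable $L^p$-sense. For every threshold $m \leq 0$ and every $p \geq 2$ we obtain
\begin{equation}
\label{eq:new}
\oalpha(A) \leq \frac{-m}{1-m} + (2\varepsilon)^{p/(p+1)},
\end{equation}
where $\varepsilon$ is at most the $L^\infty \to L^p$ norm of an operator attached to the spectrum of~$A$ below~$m$. For $m = m(A)$ one has $\varepsilon = 0$, which gives~\eqref{eq:hoffman}. Inequality~\eqref{eq:new} is the case of single edges in a more general bound, Theorem~\ref{th:main}, which applies whenever the operator is assembled from complete bipartite graphs. In the odd distance graph every line carries such subgraphs. Using them, together with the decoupling theorem of Bourgain and Demeter~\cite{BD}, we determine the order of growth:
\begin{equation}
\label{eq:order}
cN \leq \frac{1}{\oalpha(G_N)} \leq \chim(G_N) \leq 16N
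\end{equation}
for all $N \geq 1$, with an absolute constant $c > 0$.

The general bound is proved in Section~\ref{sec:bounds}. Unlike the bounds of~\cite{BDOV}, it requires the operator to preserve nonnegativity. In Section~\ref{sec:plane} we prove~\eqref{eq:order}, and in Section~\ref{sec:theta} we show that the Hoffman bound stops at~$\sqrt{N}$ even for signed measures. We do not treat nonmeasurable colorings, and the order of growth in dimensions above two remains open.

\section{Nonlinear spectral bounds for factorized operators}
\label{sec:bounds}

\subsection{Some definitions}

In this section $(V,\mu)$ is a finite measure space and all functions are real-valued. We write $(f,g)$ and $\|f\|$ for the inner product and the norm of an $L^2$-space. Let $A\colon L^2(V) \to L^2(V)$ be bounded and self-adjoint. Following~\cite{BDOV}, a measurable set $I$ is \emph{independent} if $(Af,f) = 0$ for all $f \in L^2(V)$ supported on~$I$. We denote by $\alpha(A)$ the supremum of the measures of independent sets. When $\mu(V) = 1$ this is the \emph{independence ratio}~$\oalpha(A)$.

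The \emph{chromatic number} $\chi(A)$ is the least number of independent sets which partition~$V$. The \emph{fractional chromatic number} $\chi^*(A)$ is the infimum of $\sum_i \lambda_i$ over all finite representations $1_V = \sum_i \lambda_i 1_{C_i}$ with $\lambda_i \geq 0$ and $C_i$ independent. Integrating such a representation gives
\[
\chi(A) \geq \chi^*(A) \geq \mu(V)/\alpha(A),
\]
so each upper bound for $\alpha(A)$ below is also a lower bound for these two parameters.

\subsection{Bipartite factorizations}

\begin{definition}
A \emph{bipartite factorization} of $A$ consists of a finite measure space $(\Omega,\sigma)$, a measure preserving involution $\iota\colon \Omega \to \Omega$, and a bounded operator $\Phi\colon L^2(V) \to L^2(\Omega)$ which maps nonnegative functions to nonnegative functions, such that
\[
\Phi^* 1_\Omega = 1_V \qquad\text{and}\qquad A = \Phi^* J \Phi, \quad\text{where } Jg = g \circ \iota.
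\]
A function $\psi$ on $\Omega$ is \emph{odd} if $J\psi = -\psi$. The odd functions in $L^2(\Omega)$ form a closed subspace, denoted by $L^2_-(\Omega)$.
\end{definition}

One should think of a point of $\Omega$ as one side of a complete bipartite subgraph. The involution passes to the other side, and $\Phi f$ records the mass of~$f$ on each side.

The simplest subgraphs to use are the edges. Let $\mu(V) = 1$ and let $\sigma$ be a symmetric probability measure on $\Omega = V \times V$ with both marginals equal to~$\mu$. We call the operator defined by
\[
(Af,g) = \int_{V \times V} f(y) g(x)\, d\sigma(x,y)
\]
an \emph{adjacency operator}. Examples are the normalized adjacency matrices of finite regular graphs and the averaging operators on the sphere in~\cite[Section 4]{BDOV}. Setting $\iota(x,y) = (y,x)$ and $(\Phi f)(x,y) = f(x)$ gives a bipartite factorization of~$A$ with $\Phi^*\Phi = \Id$, which we call the \emph{edge factorization}.

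\subsection{The independence ratio of a factorized operator}

For a bounded operator $D\colon L^2_-(\Omega) \to L^2(V)$ and $2 \leq p < \infty$ put
\[
\varepsilon_p(D) = \sup\{\, \|(D\psi)_+\|_p : \text{$\psi$ odd, $|\psi| \leq 1$}\,\},
\]
where $u_+ = \max\{u,0\}$.

\begin{theorem}
\label{th:main}
Let $A$ have a bipartite factorization and let $2 \leq p < \infty$. Suppose that $\Phi^* = D_0 + D_1$ on $L^2_-(\Omega)$, with bounded operators $D_0, D_1\colon L^2_-(\Omega) \to L^2(V)$. Let $I$ be an independent set of positive measure and put $s = 2\sigma(\{\Phi 1_I > 0\})$. Then $s \leq \sigma(\Omega)$ and
\begin{equation}
\label{eq:main}
\mu(I) \leq \sqrt{s}\, \|D_0^* 1_I\| + \varepsilon_p(D_1)\, \mu(I)^{1 - 1/p}.
\end{equation}
In particular,
\begin{equation}
\label{eq:main2}
\alpha(A)^{1/p} \leq \bigl(\|D_0\|^2 \sigma(\Omega)\bigr)^{1/p} + \varepsilon_p(D_1).
\end{equation}
\end{theorem}

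\begin{proof}
The function $h = \Phi 1_I$ is nonnegative, and $(Jh,h) = (A1_I,1_I) = 0$. Hence the sets $E = \{h > 0\}$ and $\iota(E)$ intersect in a nullset, and $s \leq \sigma(\Omega)$. The function
\[
\psi = 1_E - 1_{\iota(E)}
\]
is odd and satisfies $|\psi| \leq 1$, $\|\psi\|^2 = s$, and $\psi h = h$ almost everywhere. Therefore
\[
\mu(I) = (\Phi^* 1_\Omega, 1_I) = (1_\Omega, h) = (\psi, h) = (\psi, D_0^* 1_I) + (D_1 \psi, 1_I).
\]
Applying Cauchy-Schwarz to the first term and H\"older's inequality to the second gives~\eqref{eq:main}.

Now write $\beta = \mu(I)$ and $H = \|D_0\|^2 \sigma(\Omega)$. Dividing \eqref{eq:main} by~$\beta$ yields
\[
1 \leq (H/\beta)^{1/2} + \varepsilon_p(D_1) \beta^{-1/p}.
\]
If $\beta > H$, then $(H/\beta)^{1/2} \leq (H/\beta)^{1/p}$, and so $\beta^{1/p} \leq H^{1/p} + \varepsilon_p(D_1)$. If $\beta \leq H$, this last inequality is trivial.
\end{proof}

The nonlinear step is the passage from $h - Jh$ to its sign~$\psi$. It produces a bounded function no matter how concentrated $h$ is.

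The proof has several precedents. Klartag and Regev~\cite{KR} control some eigenspaces of an averaging operator by $L^p$-estimates and the others by their eigenvalues. Guth, Iosevich, Ou, and Wang~\cite{GIOW} split a distance measure into a part which is small in~$L^1$ and a part which is bounded in~$L^2$. For finite graphs, $L^p$-analogues of the extreme eigenvalue were studied by Amghibech~\cite{Amghibech}.

\subsection{Relation to Hoffman's bound}

We now specialize to the edge factorization and make~\eqref{eq:new} precise.

\begin{theorem}
\label{th:ratio}
Let $A$ be an adjacency operator with its edge factorization. Let $m \leq 0$, let $2 \leq p < \infty$, and let $P$ be the spectral projection of~$A$ for the interval $(-\infty,m)$. Then
\[
\oalpha(A) \leq \frac{-m}{1-m} + \bigl(2\varepsilon_p(P\Phi^*)\bigr)^{p/(p+1)}.
\]
\end{theorem}

If there is an independent set of positive measure, then $m(A) \leq 0$ and we may take $m = m(A)$. Then $P = 0$, and we get Theorems 2.2--2.4 of~\cite{BDOV} for adjacency operators, in the form~\eqref{eq:hoffman}.

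\begin{proof}
Put $H = -m/(1-m)$ and $\varepsilon = \varepsilon_p(P\Phi^*)$, and let $I$ be independent with $\beta = \mu(I) > H$. We use Theorem~\ref{th:main} with $D_0 = (\Id - P)\Phi^*$ and $D_1 = P\Phi^*$. Here $s = 2\beta$. The orthogonal projection onto $L^2_-(\Omega)$ is $(\Id - J)/2$, so
\[
D_0 D_0^* = \tfrac12 (\Id - P)(\Id - A).
\]
This positive operator has norm at most $(1-m)/2$ and annihilates~$1_V$. Hence $\|D_0^* 1_I\|^2 \leq (1-m)\beta(1-\beta)/2$, and \eqref{eq:main} becomes
\[
1 \leq \sqrt{(1-m)(1-\beta)} + \varepsilon \beta^{-1/p}.
\]
Since $(1-m)(1-\beta) = 1 - (1-m)(\beta - H)$, the square root is at most $1 - (\beta - H)/2$. Thus $(\beta - H)^{1+1/p} \leq (\beta - H)\beta^{1/p} \leq 2\varepsilon$.
\end{proof}

At the other extreme, the choice $D_0 = 0$ in~\eqref{eq:main2} gives $\oalpha(A) \leq \varepsilon_p(\Phi^*)^p$. For compact operators nothing is lost in the limit.

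\begin{theorem}
Let $A$ be a compact adjacency operator with its edge factorization. Then $\varepsilon_p(\Phi^*)^p$ decreases to $\oalpha(A)$ as $p \to \infty$.
\end{theorem}

This covers finite regular graphs, and by \cite[Section 4.1]{BDOV} also the graphs on~$S^{n-1}$, $n \geq 3$, given by one inner product in~$(-1,1)$.

\begin{proof}
If $|\psi| \leq 1$, then $|\Phi^*\psi| \leq 1$. So $\varepsilon_p(\Phi^*)^p$ decreases to a limit $\gamma \geq \oalpha(A)$. For each integer $p \geq 2$ choose an odd $\psi_p$ with $|\psi_p| \leq 1$ and $\|(\Phi^*\psi_p)_+\|_p^p \geq \gamma - 1/p$. The set $X_p = \{\Phi^*\psi_p \geq 1 - p^{-1/2}\}$ then has measure at least $\gamma - 1/p - e^{-\sqrt{p}}$. As $\psi_p$ is odd, its integral over $X_p \times X_p$ vanishes, and so
\[
(1 - p^{-1/2})\mu(X_p) \leq \int_{X_p \times (V \setminus X_p)} \psi_p \, d\sigma \leq \mu(X_p) - (A1_{X_p}, 1_{X_p}).
\]
Hence $(A1_{X_p}, 1_{X_p}) \to 0$. Let $f$ be the weak limit of a subsequence of the functions~$1_{X_p}$. Then $0 \leq f \leq 1$ and $(f,1_V) \geq \gamma$, and compactness gives $(Af,f) = 0$. So $I = \{f > 0\}$ satisfies $\sigma(I \times I) = 0$ and $\mu(I) \geq \gamma$.
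\end{proof}

The use of weak limits in this proof is taken from DeCorte and Pikhurko~\cite{DP}.

\section{Graphs on the Euclidean plane}
\label{sec:plane}

From now on $X \lesssim Y$ means that $X \leq CY$ for an absolute constant~$C$. Let $\omega_r$ be the rotationally invariant probability measure on the circle~$rS^1$, and let $\omega = \omega_1$. For $\theta \in S^1$ let $\theta^\perp$ be $\theta$ rotated by~$\pi/2$.

\subsection{The odd distance graph}

For a Borel set $V \subseteq \R^2$ let $L(V)$ be the set of pairs $(\theta,t) \in S^1 \times \R$ for which the line $t\theta^\perp + \R\theta$ meets $V$ in positive length, and put
\[
\Fav(V) = \int_{L(V)} d\omega(\theta)\, dt.
\]
This is the \emph{Favard length}, the mean length of the projections of~$V$, in a version which ignores nullsets. It is therefore defined for all Lebesgue measurable sets. It is monotone, and $\Fav(V) \leq \diam V$.

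\begin{theorem}
\label{th:favard}
If $I \subseteq \R^2$ is measurable and no two of its points are at an odd integer distance, then $\vol(I) \lesssim \Fav(I)$.
\end{theorem}

The order is best possible for sets of any large size: the union of the open discs of diameter one centered at $(2,0), (4,0), \ldots, (2N,0)$ has no odd distance, has area $\pi N/4$, and has diameter less than~$2N$.

As in~\cite{BDOV}, let $\oalpha(G_N)$ be the supremum of the upper densities of measurable independent sets of~$G_N$, and let $\chim(G_N)$ be the least number of such sets which partition the plane.

\begin{theorem}
\label{th:order}
There is a constant $c > 0$ such that for all $N \geq 1$,
\[
cN \leq \frac{1}{\oalpha(G_N)} \leq \chim(G_N) \leq 16N.
\]
\end{theorem}

\begin{proof}[Proof, assuming Theorem~\ref{th:favard}]
Tile the plane by squares of side~$N$. The part of an independent set of $G_N$ inside one square has diameter less than~$2N$, so it has no odd distance at all, and its area is $O(N)$. Hence $\oalpha(G_N) \lesssim 1/N$. The second inequality holds because upper density is subadditive.

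For the third, give the point $(x_1,x_2)$ the color
\[
(\lfloor 2x_1 \rfloor \bmod 4,\ \lfloor 2x_2 \rfloor \bmod 4N).
\]
Let $x$ and $y$ have the same color. If $\lfloor 2x_2 \rfloor \neq \lfloor 2y_2 \rfloor$, then their distance exceeds $2N - 1/2$. Otherwise $|x_2 - y_2| < 1/2$, and $|x_1 - y_1|$ differs by less than $1/2$ from an even integer~$2j$. The distance then lies in $(2j - 1/2, 2j+1)$.
\end{proof}

\subsection{A factorization through lines}
\label{ssec:lines}

Equip $\Omega_\infty = S^1 \times \R \times \R/2\Z$ with the measure $d\sigma = d\omega(\theta)\, dt\, ds$ and the involution $\iota(\theta,t,s) = (\theta,t,s+1)$. For functions $f$ on $\R^2$ and $g$ on $\Omega_\infty$ set
\[
(\Phi f)(\theta,t,s) = \sum_{j \in \Z} f\bigl(t\theta^\perp + (s+2j)\theta\bigr),
\qquad
(Bg)(x) = \int_{S^1} g(\theta, x \cdot \theta^\perp, x \cdot \theta)\, d\omega(\theta).
\]
For nonnegative Borel functions Fubini's theorem gives $(\Phi f, g) = (f, Bg)$, and in particular $\int \Phi f\, d\sigma = \int f\, dx$.

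Let $V$ be a bounded Borel set with Lebesgue measure. If $f$ is supported on~$V$, then $|\Phi f|^2 \leq (1 + \diam V)\Phi(|f|^2)$. So $\Phi\colon L^2(V) \to L^2(\Omega_\infty)$ is bounded, with adjoint $g \mapsto (Bg)|_V$. In particular, $B$ is continuous from $L^2(\Omega_\infty)$ to $L^2_{\rm loc}(\R^2)$.

For $f \in L^2(V)$ the function $\Phi f$ vanishes outside the $\iota$-invariant set
\[
\Omega_V = L(V) \times \R/2\Z, \qquad\text{where } \sigma(\Omega_V) = 2\Fav(V).
\]
Since $\Phi$ preserves integrals, $\Phi^* 1_{\Omega_V} = 1_V$. We thus have a bipartite factorization, with $\Omega = \Omega_V$, of the operator
\[
A_V f = \Phi^* J \Phi f = 2\sum_{r = 1,3,5,\ldots} (f * \omega_r)|_V.
\]
Every measurable subset of $V$ without odd distances is independent for~$A_V$.

Call a function on $\Omega_\infty$ \emph{balanced} if its integral over $s$ vanishes for almost all~$(\theta,t)$. Odd functions are balanced. The splitting required by Theorem~\ref{th:main} is provided by the next result.

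\begin{theorem}
\label{th:split}
On the real-valued balanced functions in $L^2(\Omega_\infty)$ one can write $B = B_0 + B_1$, with continuous linear maps $B_0$, $B_1$ into the real space $L^2_{\rm loc}(\R^2)$, so that
\[
\|B_0 \psi\|_{L^2(\R^2)} \leq 4\|\psi\|_2 \qquad\text{and}\qquad \|B_1\psi\|_{L^6(\R^2)}^6 \lesssim \|\psi\|_\infty^4 \|\psi\|_2^2.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:favard}, assuming Theorem~\ref{th:split}]
Let $V$ be a bounded Borel set. Extend odd functions on $\Omega_V$ by zero and put $D_i\psi = (B_i\psi)|_V$. Then $\|D_0\| \leq 4$ and $\varepsilon_6(D_1)^6 \lesssim \sigma(\Omega_V)$. So~\eqref{eq:main2} gives $\alpha(A_V) \lesssim \Fav(V)$. If $V \subseteq I$, then $V$ itself is independent, and we get $\vol(V) \lesssim \Fav(I)$. Now take the supremum over all such~$V$.
\end{proof}

The proof of Theorem~\ref{th:split} occupies the next three subsections.

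\subsection{Some Fourier analysis}

Functions may now be complex-valued. Put $\Lambda = \frac12\Z \setminus \{0\}$. A balanced $g \in L^2(\Omega_\infty)$ has an expansion
\[
g(\theta,t,s) = \sum_{\lambda \in \Lambda} \int_\R \widehat{g}(\theta,\tau,\lambda) e^{2\pi i(\tau t + \lambda s)}\, d\tau,
\qquad
\|g\|_2^2 = 2\sum_{\lambda \in \Lambda} \iint |\widehat{g}|^2\, d\tau\, d\omega.
\]
If $\widehat{g}$ has bounded support, then it is integrable, and
\begin{equation}
\label{eq:B}
(Bg)(x) = \sum_{\lambda \in \Lambda} \iint \widehat{g}(\theta,\tau,\lambda) e^{2\pi i x \cdot (\lambda\theta + \tau\theta^\perp)}\, d\tau\, d\omega(\theta).
\end{equation}

Let $\Scal = \{2^{k/2} : k \in \Z\}$. We fix a smooth function $\varphi\colon \R \to [0,1]$, supported in $[1,2]$, with $\sum_{a \in \Scal} \varphi(y/a) = 1$ for all $y > 0$.

We use one deep result, the decoupling theorem for the truncated cone
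\[
\Gamma = \{\,(\xi, |\xi|) : \xi \in \R^2,\ 1 \leq |\xi| \leq 2\,\}.
\]

\begin{theorem}[{Bourgain and Demeter \cite[Theorem 1.2]{BD}}]
\label{th:BD}
For every $\eta > 0$ there is a constant $C_\eta$ with the following property. Partition $S^1$ into $M$ arcs of equal length. For $j = 1, \ldots, M$ let $F_j \in L^2(\R^3)$ have its Fourier transform supported in the set of those $(\xi,\lambda)$ within distance $M^{-2}$ of $\Gamma$ for which $\xi/|\xi|$ lies in the $j$-th arc. Then
\[
\Bigl\|\sum_j F_j\Bigr\|_6 \leq C_\eta M^\eta \Bigl(\sum_j \|F_j\|_6^2\Bigr)^{1/2}.
\]
\end{theorem}

With $\eta = 1/12$ and H\"older's inequality this gives
\begin{equation}
\label{eq:decoupling}
\Bigl\|\sum_j F_j\Bigr\|_6^6 \lesssim M^{5/2} \sum_j \|F_j\|_6^6.
\end{equation}

\subsection{The spectral estimate}

\begin{lemma}
\label{lem:L2}
Let $0 < b \leq 1$ and let $g \in L^2(\Omega_\infty)$ be balanced, with $\widehat{g} = 0$ for $|\tau| < b$. Then $\|Bg\|_{L^2(\R^2)}^2 \leq 2b^{-1}\|g\|_2^2$.
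\end{lemma}

\begin{proof}
By the continuity of $B$ into $L^2_{\rm loc}(\R^2)$ we may assume that $\widehat{g}$ has bounded support. Fix $\lambda$ and the sign of~$\tau$. The map $(\theta,\tau) \mapsto \xi = \lambda\theta + \tau\theta^\perp$ is then a bijection onto $\{|\xi| > |\lambda|\}$, and $d\xi = 2\pi|\tau|\, d\tau\, d\omega(\theta)$. So by~\eqref{eq:B} the Fourier transform of $Bg$ is
\[
\widehat{Bg}(\xi) = \sum \frac{\widehat{g}(\theta,\tau,\lambda)}{2\pi|\tau|},
\]
summed over the triples with $\lambda\theta + \tau\theta^\perp = \xi$ and $|\tau| \geq b$. There is one such triple for each pair $(\tau,\lambda)$ with $\tau^2 + \lambda^2 = |\xi|^2$ and $|\tau| \geq b$.

Consider the pairs with $\tau, \lambda > 0$. For the one with the largest~$\lambda$ we use $1/\tau \leq 1/b$. For each of the others,
\[
\frac{1}{\tau} = \frac{1}{\sqrt{|\xi|^2 - \lambda^2}} \leq 2\int_\lambda^{\lambda + 1/2} \frac{dy}{\sqrt{|\xi|^2 - y^2}},
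\]
and the right-hand sides add up to at most~$\pi$. Counting the four choices of signs,
\[
\sum \frac{1}{2\pi|\tau|} \leq \frac{4}{2\pi}\Bigl(\frac1b + \pi\Bigr) \leq \frac4b.
\]
Cauchy-Schwarz and the same change of variables now give
\[
\int |\widehat{Bg}|^2\, d\xi \leq \frac4b \int \sum \frac{|\widehat{g}(\theta,\tau,\lambda)|^2}{2\pi|\tau|}\, d\xi = \frac4b \sum_{\lambda \in \Lambda} \iint |\widehat{g}|^2\, d\tau\, d\omega = \frac2b \|g\|_2^2. \qedhere
\]
\end{proof}

The estimate deteriorates as $b \to 0$, that is, for frequencies $\xi$ close to the circles $|\xi| \in \Lambda$. This is the part of the spectrum that we discard.

\subsection{The discarded part of the spectrum}

\begin{lemma}
\label{lem:L6}
Let $a \geq 1/4$ and $0 < b \leq 1/8$. Let $g \in L^2(\Omega_\infty)$ be balanced and bounded, with $\widehat{g}$ supported where $a \leq \lambda \leq 2a$ and $b \leq |\tau| \leq 2b$. Then
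\[
\|Bg\|_{L^6(\R^2)}^6 \lesssim (b/a)^{1/2}\, \|g\|_\infty^4 \|g\|_2^2.
\]
\end{lemma}

\begin{proof}
We add a variable $z$ which lifts the circles $|\xi| = \lambda$ to a cone. Let $M = \lfloor a/(2b) \rfloor$, so that $M \geq 1$ and $a/(4b) \leq M \leq a/(2b)$. Partition $S^1$ into consecutive arcs $\Theta_j$, $j \in \Z/3M\Z$, of equal length. Taking $g$ continuous in $(t,s)$, define
\[
U_j(x,z) = \int_{\Theta_j} g(\theta, x \cdot \theta^\perp, x \cdot \theta + z)\, d\omega(\theta), \qquad U = \sum_j U_j.
\]
These functions have period $2$ in~$z$, and $U(x,0) = (Bg)(x)$.

We have $|U_j| \leq \|g\|_\infty/(3M)$. Lemma~\ref{lem:L2}, applied to $1_{\Theta_j}(\theta) g(\theta,t,s+z)$, gives $\|U_j(\cdot,z)\|_2^2 \leq 2b^{-1}\|1_{\Theta_j} g\|_2^2$. So for every~$z$,
\begin{equation}
\label{eq:pieces}
\sum_j \int_{\R^2} |U_j(x,z)|^6\, dx \lesssim M^{-4} b^{-1} \|g\|_\infty^4 \|g\|_2^2.
\end{equation}

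By~\eqref{eq:B}, the frequencies of $U_j$ are of the form $(\xi,\lambda)$ with $\xi = \lambda\theta + \tau\theta^\perp$, where $\theta \in \Theta_j$, $a \leq \lambda \leq 2a$, and $|\tau| \leq 2b$. For these,
\[
0 \leq \frac{|\xi| - \lambda}{a} \leq \frac{\tau^2}{2\lambda a} \leq \frac{2b^2}{a^2} \leq \frac{1}{2M^2},
\]
so $(\xi,\lambda)/a$ is within distance $M^{-2}/2$ of~$\Gamma$. The angle between $\xi$ and $\theta$ is at most $2b/a \leq 1/M$, which is less than the length $2\pi/(3M)$ of one arc. So $\xi/|\xi|$ lies in $\Theta_{j-1} \cup \Theta_j \cup \Theta_{j+1}$. When $j$ runs through one residue class modulo~$3$, these unions partition $S^1$ into $M$ equal arcs.

Let $w \neq 0$ be a Schwartz function on $\R$ whose Fourier transform has compact support. For all large $\rho$, the functions $U_j(x,z)w(z/\rho)$ with $j$ in one residue class satisfy the hypothesis of Theorem~\ref{th:BD} after a dilation of $\R^3$ by the factor~$a$. Dilations do not affect~\eqref{eq:decoupling}. We add the three classes by the triangle inequality, divide by~$\rho$, and let $\rho \to \infty$. For a bounded periodic function~$G$, the expression $\rho^{-1}\int G(z)|w(z/\rho)|^6\, dz$ tends to $\|w\|_6^6$ times the mean of~$G$. Together with~\eqref{eq:pieces} we obtain
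\begin{equation}
\label{eq:spacetime}
\int_0^2\!\int_{\R^2} |U|^6\, dx\, dz \lesssim M^{5/2} \sum_j \int_0^2\!\int_{\R^2} |U_j|^6\, dx\, dz \lesssim M^{-3/2} b^{-1} \|g\|_\infty^4 \|g\|_2^2.
\end{equation}

It remains to return to $z = 0$. For fixed~$x$, the function $U(x,z)^3$ is a trigonometric polynomial in $z$ with frequencies in $\frac12\Z \cap [3a,6a]$. There are at most $6a + 1 \leq 10a$ of them, so Cauchy-Schwarz and Parseval's identity give
\[
|U(x,0)|^6 \leq 5a \int_0^2 |U(x,z)|^6\, dz.
\]
Integrate over~$x$, apply~\eqref{eq:spacetime}, and use $(a/b)M^{-3/2} \lesssim (b/a)^{1/2}$.
\end{proof}

Estimating the angular pieces of a wave by their $L^2$- and $L^\infty$-norms, as in~\eqref{eq:pieces}, goes back to Wolff~\cite{Wolff}, who proved the first decoupling inequality for the cone.

\begin{proof}[Proof of Theorem~\ref{th:split}]
Let $Q$ be the operator on $L^2(\Omega_\infty)$ which acts in the variable~$t$ as the Fourier multiplier
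\[
q(\tau) = \sum_{b \in \Scal,\ b \leq 1/8} \varphi(|\tau|/b).
\]
The function $q$ is even, takes values in $[0,1]$, and equals $1$ for $0 < |\tau| \leq 1/8$. So $Q$ preserves real-valued balanced functions. Put $B_0 = B(\Id - Q)$ and $B_1 = BQ$. The bound for $B_0$ is Lemma~\ref{lem:L2} with $b = 1/8$.

For the second bound we may assume that $\psi$ is bounded. Let $\psi_{a,b}$ be obtained by multiplying $\widehat{\psi}$ by $\varphi(|\tau|/b)\varphi(\lambda/a)$. If we regard $\psi$ as a function of $(t,s) \in \R^2$, this is convolution with a kernel whose $L^1$-norm does not depend on $a$ and~$b$. Hence $\|\psi_{a,b}\|_\infty \lesssim \|\psi\|_\infty$, and clearly $\|\psi_{a,b}\|_2 \leq \|\psi\|_2$. Since $\psi$ is real-valued and the positive elements of $\Lambda$ are at least~$1/2$,
\[
Q\psi = 2\Real \sum_{a \geq 1/4}\ \sum_{b \leq 1/8} \psi_{a,b},
\]
where $a, b \in \Scal$ and the sum converges in~$L^2(\Omega_\infty)$. By the continuity of~$B$ and Lemma~\ref{lem:L6},
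\[
\|B_1\psi\|_6 \lesssim \|\psi\|_\infty^{2/3} \|\psi\|_2^{1/3} \sum_{a \geq 1/4} a^{-1/12} \sum_{b \leq 1/8} b^{1/12}.
\]
Both sums are convergent geometric series.
\end{proof}

\subsection{Other residue classes}

Theorem~\ref{th:split} holds for all balanced functions, and this gives an extension of Theorem~\ref{th:favard}.

\begin{theorem}
Let $0 < \gamma \leq 1$ and let $V \subseteq \R^2$ be a Borel set. Suppose that for every $(\theta,t)$ the image of $\{\, s : t\theta^\perp + s\theta \in V \,\}$ in $\R/2\Z$ has measure at most $2(1-\gamma)$. Then $\vol(V) \lesssim \gamma^{-6}\Fav(V)$.
\end{theorem}

\begin{proof}
We may assume that $V$ is bounded. Let $h = \Phi 1_V$, and let $\zeta(\theta,t) \geq \gamma$ be the proportion of $s \in \R/2\Z$ with $h(\theta,t,s) = 0$. The function $\psi$ which equals $\zeta - 1_{\{h = 0\}}$ on $\Omega_V$ and vanishes elsewhere is balanced, and $|\psi| \leq 1$. Theorem~\ref{th:split} and H\"older's inequality give
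\[
\gamma \vol(V) \leq (\psi,h) = (B\psi, 1_V) \lesssim \Fav(V)^{1/2}\vol(V)^{1/2} + \Fav(V)^{1/6}\vol(V)^{5/6}.
\]
The claim follows whichever of the last two terms is larger.
\end{proof}

If $r \notin 2\Z$ and no distance in $V$ is congruent to $\pm r$ modulo~$2$, then each of these images is disjoint from its translate by~$r$, and we can take $\gamma = 1/2$. After scaling we find that for all real $d > 0$ and $r \notin d\Z$, a measurable set $V$ with no distance in $\pm r + d\Z$ satisfies $\vol(V) \lesssim d \Fav(V)$.

\section{Comparison with the linear spectral bound}
\label{sec:theta}

Let $\nu$ be a nonzero, finite, centrally symmetric signed Borel measure supported on the circles of radii $1, 3, \ldots, 2N-1$. The bounds of \cite[Sections 3.1 and 3.2]{BDOV} are
\[
\chim(G_N) \geq 1 + \frac{\sup \widehat{\nu}}{-\inf \widehat{\nu}}
\qquad\text{and}\qquad
\frac{1}{\oalpha(G_N)} \geq 1 + \frac{\widehat{\nu}(0)}{-\inf \widehat{\nu}}.
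\]
Optimizing over $\nu$ is the analogue of computing the $\vartheta$-number. We show that the optimum is at most of the order of the square root of the true value.

\begin{theorem}
Every such measure satisfies $\sup \widehat{\nu} \lesssim \sqrt{N}\,(-\inf \widehat{\nu})$.
\end{theorem}

\begin{proof}
Put $\kappa = -\inf\widehat{\nu}$ and fix $u \in \R^2$. The Fourier transform of the measure $\cos(2\pi u \cdot x)\, d\nu(x)$ is at least $-\kappa$ everywhere and equals $\widehat{\nu}(u)$ at the origin. Averaging this measure over rotations, we get real numbers $c_r$, for $r = 1, 3, \ldots, 2N-1$, such that
\[
\sum_r c_r = \widehat{\nu}(u) \qquad\text{and}\qquad \sum_r c_r J_0(rt) \geq -\kappa \quad\text{for all } t \geq 0,
\]
where $J_0$ is the Bessel function of order zero. We compare both sums with
\[
T(t) = \sum_r c_r r^{-1/2} \cos(rt - \pi/4).
\]

By Cauchy-Schwarz and Parseval's identity, $\sum_r |c_r| r^{-3/2} \lesssim \|T\|_\infty$. So the expansion $J_0(y) = \sqrt{2/(\pi y)}\cos(y - \pi/4) + O(y^{-3/2})$ gives
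\[
\sqrt{\pi t/2}\, \sum_r c_r J_0(rt) = T(t) + O(\|T\|_\infty/t) \qquad\text{for } t \geq 1.
\]
All $r$ are odd, so $T(t + \pi) = -T(t)$, and $T$ takes the value $-\|T\|_\infty$ in every interval $[t_0, t_0 + 2\pi]$. Choosing for $t_0$ a large absolute constant shows that $\|T\|_\infty \lesssim \kappa$.

Next write $\sqrt{y}\,\varphi(y) = \int_\R k(v) e^{iyv}\, dv$ with $k \in L^1(\R)$, the left-hand side being zero for $y \leq 0$. The coefficient of $e^{irt}$ in $T$ is $\frac12 c_r r^{-1/2} e^{-i\pi/4}$. Hence for $a \in \Scal$,
\[
\Bigl|\sum_r c_r \varphi(r/a)\Bigr| = 2\sqrt{a}\, \Bigl|\int_\R k(v) T(v/a)\, dv\Bigr| \lesssim \sqrt{a}\, \|T\|_\infty.
\]
Summing over $a \leq 2N$ gives $\widehat{\nu}(u) \lesssim \sqrt{N}\,\|T\|_\infty \lesssim \sqrt{N}\,\kappa$.
\end{proof}

\end{document}
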